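\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\sA}{\mathsf A}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sO}{\mathsf O}
\newcommand{\sU}{\mathsf U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\op}{\mathrm{op}}
\newcommand{\seq}{\mathsf{seq}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
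\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A cavity representation for Gaussian matrices]{A cavity representation for arbitrary functions of a Gaussian matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The analysis of approximate message passing (AMP) rests on writing a product $Ax$ as a Gaussian vector plus an Onsager term. We prove such a decomposition for every vector $x$ that depends on $A$, however it is produced, and for every centered $n\times n$ Gaussian matrix whose covariance operator has norm $O(1/n)$. Any system of constraints on $(x,Ax)$, convex or not, that is satisfiable with probability $e^{-o(n)}$ remains approximately satisfiable when $A$ is replaced by an operator for which the decomposition is exact.

This yields a Gordon-type inequality for arbitrary covariances and matrix-valued variables, and state evolution for non-separable AMP with arbitrarily correlated entries. It determines the Wasserstein radius of the projections of a Gaussian point cloud in every fixed dimension. It also proves the conjecture of Bao, Han and Xu on convex regularized least squares under a general variance profile, including the Lasso.

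The proof reduces all such problems to the maximum of a bilinear form. That maximum is bounded by a Sudakov--Fernique argument in which the comparison of increments has to hold for only one pair in each large family of replicas.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $A$ be a large Gaussian matrix and let $x$ depend on $A$. It may be the iterate of an algorithm, an estimator, an eigenvector or a ground state. The cavity method predicts that
\begin{equation}\label{eq:cavity}
Ax\approx\text{Gaussian vector}+\text{Onsager term},
\end{equation}
where the Gaussian vector has the covariance that $Ax$ would have if $x$ were independent of $A$. Three lines of work give sharp information on such products.

The first is the theory of AMP. For rotationally invariant Gaussian matrices, \eqref{eq:cavity} was proved along the iterates by Bolthausen \cite{Bol} and by Bayati and Montanari \cite{BM}; see \cite{BMN,Ree} for non-separable nonlinearities. Variance profiles are treated in \cite{BLM}, and correlation between $A_{ij}$ and $A_{ji}$ in \cite{GHN}. Bao, Han and Xu \cite{BHX} prove an entrywise leave-one-out form of \eqref{eq:cavity} for independent entries with any bounded profile. All of these proofs follow $x$ through the recursion that defines it.

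The second is Gordon's inequality \cite{Gor} and its convex form \cite{TAH}. It needs no algorithm and applies to nonconvex sets, but it concerns one vector and a matrix with i.i.d.\ entries. There are extensions to special covariances, such as finite sums of Kronecker products of positive semidefinite matrices \cite{ABG,MHA}. Nonconvex problems in several vectors remain difficult even for i.i.d.\ entries. For example, Montanari and Zhou \cite{MZ} determine how non-Gaussian a one-dimensional projection of a Gaussian point cloud can be, but in higher dimensions they obtain the answer only up to a constant factor.

The third is strong convergence in free probability \cite{HT,BBvH}. It allows general covariances, but its conclusions are spectral. Comparison arguments for the spectral edges appear in \cite{CY,Sto}.

This paper proves a form of \eqref{eq:cavity} that asks nothing of $x$ beyond a norm bound, and nothing of the covariance of $A$ beyond the mean-field scaling.

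\subsection{A cavity representation}

Write $A=\sum_kg_kA_k$ with independent standard Gaussians $g_k$. We replace $g_k$ by $\sU_k+\sU_k^*$, where the $\sU_k$ map the $L^2$ space of a probability space isometrically onto independent Gaussian subspaces of itself. This gives an operator on random vectors,
\[
\sA X=\sum_kA_k\sU_kX+\sum_kA_k\sU_k^*X .
\]
For every $X$ the first sum is exactly Gaussian, with the covariance predicted in \eqref{eq:cavity}. The second is the Onsager term. For iterative algorithms and i.i.d.\ entries, this splitting appears in \cite{Yang,JP}. It is analogous to the creation and annihilation operators of free probability.

Our main result, Theorem \ref{thm:main}, says that for any set $F$ of pairs $(x,y)$ with $|x|=O(\sqrt n)$,
\begin{equation}\label{eq:informal}
\begin{gathered}
\Prob\big((x,Ax)\in F\text{ for some }x\big)\ge e^{-o(n)}\\
\Longrightarrow\quad (X,\sA X)\text{ is within }o(\sqrt n)\text{ of }F\text{ for some }(\sU_k)\text{ and }X .
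\end{gathered}
\end{equation}
Block matrices are allowed, so $F$ may constrain any fixed number of products with $A$ and $A^\top$. To show that all solutions of a random problem have some property, it therefore suffices to show this for $\sA$. That is usually a short computation in a Hilbert space. Studying a matrix through all pairs $(x,Ax)$ is also the viewpoint of \cite{BS}.

\subsection{Proof techniques}

We first split $A=J^{-1/2}\sum_{j\le J}A^j$ into many independent copies. Up to a uniformly small error, $|y-Ax|^2$ is affine in each vector $A^jx$. The copies can thus be replaced one at a time, and each replacement only requires an upper bound on the maximum of a bilinear form. No min-max comparison is used.

For a general covariance, the inequality between increments that the Sudakov--Fernique theorem would require is false. We show that it cannot fail for all pairs in a large family of replicas. The Ghirlanda--Guerra identities \cite{GG} turn a failure of positive probability into such a family, so failures are negligible. This follows the pattern of Talagrand's positivity principle (see \cite{Pan1}) and of Panchenko's proof that overlap matrices of vector spins are symmetric \cite{Pan2}. We obtain the necessary concentration at a maximizing value of the perturbation parameters, a device related to the contact points of Mourrat \cite{Mou}.

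Both this step and the construction of $\sU_k$ use a Wick formula that holds for any bounded random vectors after conditioning on $o(n)$ bits. Its proof uses a very noisy Gaussian observation, in the spirit of Lata{\l}a's entropy estimates \cite{Lat} and Eldan's measure decompositions \cite{Eld}.

\subsection{An application to regularized estimation}

Bao, Han and Xu \cite{BHX} find the distribution of the Ridge estimator when the design has a general variance profile. For a general convex penalty they conjecture a description through a system of $m+n$ equations, and leave it as an open question \cite[Section 3.4]{BHX}. For the Lasso with identically distributed rows the answer is known \cite{BM2,MM,CMW}.

Theorem \ref{thm:ls} proves the conjecture. The penalty need not be smooth or strongly convex, and the profile may have zero entries. Like the conjecture, the theorem assumes that the system has a bounded solution. For the Lasso we prove that it does.

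\subsection{Organization}

Section \ref{sec:main} states the representation and its general consequences, and Section \ref{sec:ls} treats regularized estimation. Section \ref{sec:steps} proves the main theorem from four intermediate results, which are established in Section \ref{sec:tech}. The other proofs are in Sections \ref{sec:rest} and \ref{sec:lsproof}. The appendix lists the standard tools.

\subsection{Notation}

We write $|\cdot|$ and $\ip\cdot\cdot$ for the Euclidean norm and inner product, $\circ$ for the entrywise product, and $\mathbb B_R=\{x\in\R^n:|x|\le R\sqrt n\}$. For random vectors, $(X,X')=\E\ip X{X'}$ and $\|X\|^2=(X,X)$. For matrices, $\ip M{M'}=\tr(M^\top M')$, and $\|\cdot\|_\op,\|\cdot\|_F,\|\cdot\|_1$ are the operator, Frobenius and trace norms. Mutual information is $I(\cdot\,;\cdot)$, and $W_p$ is the Wasserstein distance.

In the proofs, $n\to\infty$ along an arbitrary sequence of data that satisfy the hypotheses with fixed constants. All $O(\cdot)$ and $o(\cdot)$ terms are therefore uniform in the data. The subscript $\mathbf P$ means ``in probability'', and $C$ denotes a constant independent of $n$.

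\section{Main results}\label{sec:main}

\subsection{Mean-field matrices and cavity models}

\begin{definition}
A centered Gaussian matrix $A=\sum_{k=1}^Ng_kA_k\in\R^{n\times n}$ is \emph{$K$-mean-field} if $\var\ip AM\le(K/n)\|M\|_F^2$ for all $M$.
\end{definition}

This includes the GOE, bounded variance profiles, and independent rows with different covariances of norm $O(1/n)$. No independence or symmetry is required. Rectangular matrices are padded with zeros. A matrix with a bounded number of blocks, each equal to $0$, $A$ or $A^\top$, is again mean-field, with the same $g_k$ and a larger $K$.

\begin{definition}
A \emph{cavity model} is a probability space $\Omega$ with linear maps $\sU_1,\dots,\sU_N:L^2(\Omega)\to L^2(\Omega)$ such that the variables $\sU_k\phi$ are centered and jointly Gaussian, with
\[
\E[\sU_k\phi\cdot\sU_l\phi']=\mathbf 1_{k=l}\,\E[\phi\phi'].
\]
The maps act on random vectors coordinatewise, and we set
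\[
\sZ_AX=\sum_kA_k\sU_kX,\qquad \sO_AX=\sum_kA_k\sU_k^*X,\qquad \sA=\sZ_A+\sO_A .
\]
\end{definition}

For an example, let $\Omega$ carry countably many independent standard Gaussians, and let the $\sU_k$ send an orthonormal basis of $L^2(\Omega)$ to disjoint families of them. Note that $\sO_A=(\sZ_{A^\top})^*$, so the operator attached to $A^\top$ is $\sA^*$. The following rules hold in every model.

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item The vectors $\sZ_AX$ are centered and jointly Gaussian, and
\[
\E[(\sZ_AX)(\sZ_AX')^\top]=\sum_kA_k\E[XX'^\top]A_k^\top .
\]
Hence $\|\sZ_A\|^2\le\|\E A^\top A\|_\op\le K$ and $\|\sO_A\|^2\le\|\E AA^\top\|_\op\le K$.
\item Let $X\in L^2$ be a function of $Z^s=\sZ_{A^\top}X^s$, $s\le t$. If $X-\sum_sR_sZ^s$ is uncorrelated with $Z^1,\dots,Z^t$ for deterministic matrices $R_s$, then $\sO_AX=\sum_s\E[AR_sA^\top]X^s$.
\end{enumerate}
\end{lemma}

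\begin{proof}
Part (1) follows from the definitions. In (2), $\E[\sU_k\phi\mid Z^1,\dots,Z^t]$ is linear in the $Z^s$. So $\E[X\,\sU_k\phi]=\sum_sR_s\E[Z^s\sU_k\phi]=\sum_sR_sA_k^\top\E[X^s\phi]$, that is, $\sU_k^*X=\sum_sR_sA_k^\top X^s$.
\end{proof}

\subsection{The representation}

\begin{theorem}\label{thm:main}
For all $K,R\ge1$ and $\epsilon>0$ there are $c>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $A$ be $K$-mean-field, and let $F\subset\mathbb B_R\times\R^n$ be a Borel set with
\[
\Prob\big((x,Ax)\in F\text{ for some }x\big)\ge e^{-cn}.
\]
Then there are a cavity model and random vectors $X,Y$ on it such that
\[
(X,Y)\in F\ \text{ almost surely},\qquad \|Y-\sA X\|\le\epsilon\sqrt n .
\]
\end{theorem}

The next statement gives the theorem as a comparison inequality and as a description of laws.

\begin{corollary}\label{cor:gordon}
For all $K,R,\epsilon$ there are $c>0$ and $n_0$ such that the following hold when $n\ge n_0$ and $A$ is $K$-mean-field.
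\begin{enumerate}
\item Let $D\subset\mathbb B_R$ be compact, and let $\Psi(x,y)$ be continuous and $1$-Lipschitz in $y$. Let $\Psi_*$ be the infimum of $\E\Psi(X,\sA X)$ over all cavity models and all $X$ with values in $D$. With probability at least $1-e^{-cn}$,
\[
\min_{x\in D}\Psi(x,Ax)\ge\Psi_*-\epsilon\sqrt n .
\]
\item Let $x\in\mathbb B_R$ be any random vector defined jointly with $A$. The law of $(x,Ax)$ is within $W_1$-distance $\epsilon\sqrt n$ of a finite mixture of laws of pairs $(X,\sZ_AX+\sO_AX)$ in cavity models.
\end{enumerate}
\end{corollary}

If $\Psi(x,y)=\max_w\{\ip wy+\psi(x,w)\}$, part (1) is a min-max inequality over arbitrary sets. The identity $(W,\sA X)=(W,\sZ_AX)+(\sZ_{A^\top}W,X)$ displays the two linear terms of Gordon's auxiliary process.

\begin{remark}
Theorem \ref{thm:main} is one-sided, as Gordon's inequality is. It does not claim that everything possible in a cavity model occurs for $A$. The mixture in (2) is needed, for instance when $x$ equals $0$ or a fixed vector according to a coin toss. The proof gives no rate for $\epsilon$, and the error is measured in $\ell_2$. In these two respects the estimates of \cite{BHX} are stronger where they apply.
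\end{remark}

Here is a nonconvex consequence for i.i.d.\ entries. Montanari and Zhou \cite{MZ} prove it for $r=1$, and obtain the upper bound $C\sqrt{r/\alpha}$ for general $r$.

\begin{corollary}\label{cor:pp}
Let $G_1,\dots,G_m$ be independent $\mathcal N(0,I_n)$ vectors with $m/n\to\alpha\in(0,\infty)$, and fix $r\ge1$. Then, in probability,
\[
\sup_{Q\in\R^{n\times r},\ Q^\top Q=I_r}W_2\Big(\frac1m\sum_{i\le m}\delta_{Q^\top G_i},\ \mathcal N(0,I_r)\Big)\longrightarrow\sqrt{r/\alpha}.
\]
\end{corollary}

\subsection{AMP with correlated entries}

Let $A$ be symmetric and $K$-mean-field, and put $\cS[M]=\E[AMA]$. Let $f_t:(\R^n)^t\to\R^n$ be $K$-Lipschitz with $|f_t(0)|\le K\sqrt n$, where $f_0$ is a fixed vector. The state evolution is the centered Gaussian sequence defined by
\[
\E\big[Z^{t+1}(Z^{s+1})^\top\big]=\cS\big[\E\,f_t(Z^1,\dots,Z^t)f_s(Z^1,\dots,Z^s)^\top\big].
\]
Let $R_{t,s}$ be matrices of operator norm at most $K$ such that $f_t(Z^1,\dots,Z^t)-\sum_{s\le t}R_{t,s}Z^s$ is uncorrelated with $Z^1,\dots,Z^t$. If $f_t$ is $C^1$, its mean Jacobians qualify, by Stein's lemma. The AMP iteration is
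\begin{equation}\label{eq:amp}
z^{t+1}=Af_t(z^1,\dots,z^t)-\sum_{s=1}^t\cS[R_{t,s}]\,f_{s-1}(z^1,\dots,z^{s-1}).
\end{equation}

\begin{theorem}\label{thm:amp}
For all $K,T,\epsilon$ there are $c>0$ and $n_0$ such that, for $n\ge n_0$ and every $1$-Lipschitz $\psi:\R^{nT}\to\R$,
\[
\Prob\big(|\psi(z^1,\dots,z^T)-\E\psi(Z^1,\dots,Z^T)|\ge\epsilon\sqrt n\big)\le e^{-cn}.
\]
\end{theorem}

For independent entries and separable $f_t$, the matrices $\cS[R_{t,s}]$ are diagonal and reduce to the Onsager vectors of \cite{BHX}. Rectangular AMP is covered by the usual symmetric embedding.

\section{Applications to regularized estimation}\label{sec:ls}

\subsection{The fixed point equation}

Let $A\in\R^{m\times n}$ have independent entries $A_{ij}\sim\mathcal N(0,\mathscr V_{ij})$. Fix a signal $\mu_0\in\R^n$, a noise vector $\xi\in\R^m$, and a proper closed convex function $\mathsf f$ on $\R$. We study the minimizers $\hat\mu$ of
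\begin{equation}\label{eq:obj}
\tfrac12|A\mu_0+\xi-A\mu|^2+\sum_j\mathsf f(\mu_j).
\end{equation}
Write $\prox_{\mathsf f}(x;\tau)=\arg\min_u\{(u-x)^2/(2\tau)+\mathsf f(u)\}$. Given $\gamma\in(0,\infty)^n$, $b\in[0,1)^m$ and $Z\sim\mathcal N(0,I_n)$, set
\begin{gather*}
\tau_j=\Big(\sum_i\mathscr V_{ij}(1-b_i)\Big)^{-1},\qquad
\mu^\seq_j=\prox_{\mathsf f}(\mu_{0j}+\gamma_jZ_j;\tau_j),\\
d_j=\E\prox_{\mathsf f}'(\mu_{0j}+\gamma_jZ_j;\tau_j),\qquad \rho_j=\E(\mu_j^\seq-\mu_{0j})^2 .
\end{gather*}
The system proposed in \cite[Section 3.4]{BHX} is
\begin{equation}\label{eq:fpe}
\gamma_j^2=\tau_j^2\sum_i\mathscr V_{ij}(1-b_i)^2\Big(\xi_i^2+\sum_l\mathscr V_{il}\rho_l\Big),\qquad
\frac{b_i}{1-b_i}=\sum_j\mathscr V_{ij}\tau_jd_j .
\end{equation}
The conjecture is that $\hat\mu$ is distributed approximately as $\mu^\seq$ whenever \eqref{eq:fpe} has a unique and suitably bounded solution. We use the following conditions, for all $i,j$.
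\begin{enumerate}
\item[(R1)] $1/K\le m/n\le K$, $\ m\mathscr V_{ij}\le K$, $\ \sum_i\mathscr V_{ij}\ge1/K$, and $|\mu_0|^2+|\xi|^2\le Kn$.
\item[(R2)] $(\gamma,b)$ solves \eqref{eq:fpe}, with $1/K\le\gamma_j\le K$, $\ b_i\le1-1/K$ and $\E|\mu^\seq|^2\le Kn$.
\end{enumerate}

\subsection{Distribution of the estimator}

\begin{theorem}\label{thm:ls}
For all $K,\epsilon$ there are $c>0$ and $n_0$ such that the following holds for $n\ge n_0$ under (R1) and (R2). Let $\psi:\R^n\to\R$ be $1$-Lipschitz. With probability at least $1-e^{-cn}$, \eqref{eq:obj} has a minimizer, and every minimizer satisfies
\[
|\psi(\hat\mu)-\E\psi(\mu^\seq)|\le\epsilon\sqrt n .
\]
\end{theorem}

The constants do not depend on $\mathsf f$, and uniqueness in \eqref{eq:fpe} is not assumed. The statistics in \cite{BHX} are averages $n^{-1}\sum_j\psi_0(\mu_j,\mu_{0j})$ with $\psi_0$ pseudo-Lipschitz of order two. They are $O(n^{-1/2})$-Lipschitz on a ball $\mathbb B_C$, and both $\hat\mu$ and $\mu^\seq$ leave this ball with exponentially small probability. So the theorem covers them.

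For the Lasso, (R2) holds as soon as the noise is nondegenerate.

\begin{proposition}\label{prop:lasso}
Let $\mathsf f=\lambda|\cdot|$ with $\lambda\ge1/K$. Assume (R1), and that $\sum_i\mathscr V_{ij}\xi_i^2\ge1/K$ for all $j$. Then \eqref{eq:fpe} has a solution, and every solution satisfies (R2) with a constant that depends only on $K$.
\end{proposition}

\section{Proof of Theorem \ref{thm:main}: main steps}\label{sec:steps}

In Sections \ref{ss:wick}--\ref{ss:model} and Section \ref{sec:tech}, $B=\sum_kg_kB_k$ is a symmetric $K$-mean-field matrix. Put
\[
\cS[M]=\sum_kB_kMB_k,\qquad \hat B(b,c)=\sum_k\ip b{B_kc}B_k,\qquad \cT(a,b,c)=\hat B(b,c)a .
\]
Then
\begin{equation}\label{eq:sym}
\cT(a,b,c)=\cS[ab^\top]c=\cS[ac^\top]b,\qquad \ip d{\cT(a,b,c)}=\cov\big(\ip d{Ba},\ip b{Bc}\big).
\end{equation}
The map $\cS$ is self-adjoint, preserves positive semidefiniteness, and commutes with transposition. The matrix $\hat B(b,c)$ is the covariance operator of $B$ applied to $bc^\top$. This gives the first bound below, and the others follow from it by \eqref{eq:sym} and summation over bases:
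\begin{equation}\label{eq:bounds}
\begin{gathered}
\|\hat B(b,c)\|_F\le\frac Kn|b||c|,\qquad \|\cS[M]\|_\op\le\frac Kn\|M\|_1,\\
\sum_{i,j}|\cT(a,e_i,e_j)|^2\le\frac{K^2}n|a|^2,\qquad \sum_{i,j}\|\cS[e_ie_j^\top]\|_F^2\le K^2 .
\end{gathered}
\end{equation}

\subsection{A Wick formula for arbitrary vectors}\label{ss:wick}

\begin{lemma}\label{lem:wick}
Fix $r,R$. Let $v=(v_1,\dots,v_r)$ be random vectors in $\mathbb B_R$, and let $\vartheta$ be a discrete random variable. There is an observation $\omega$, generated from $v$ and independent noise, with $I(v;\omega\mid\vartheta)=O(n/\log n)$ and the following properties. Let $\E'$ and $\cov'$ denote conditioning on $(\vartheta,\omega)$, and let $a,b,c$ be any of the $v_i$.
\begin{enumerate}
\item $\E\|\cov'(v)\|_F^2=O(n\log n)$.
\item $\E\|\cS[ab^\top]-\cS[\E'ab^\top]\|_F^2=O(\log^2n)$.
\item The vector $\varrho(a,b,c)=\cT(a,b,c)-\cS[\E'ab^\top]c-\cS[\E'ac^\top]b$ satisfies $\E|\varrho-\E'\varrho|^2=o(n)$.
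\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cells}
Fix $R$. There is a Borel map $\Sigma$ on $\mathbb B_R$ with $e^{o(n)}$ values such that $0\preceq\Sigma(s)\preceq KR^2I$ and $\|\cS[ss^\top]-\Sigma(s)\|_F\le n^{1/8}$ for all $s$.
\end{lemma}

We call the level sets of $\Sigma$ \emph{cells}.

\subsection{The comparison inequality}

For $s\in\mathbb B_R$, $\zeta\in\R^n$ and $\kappa>0$, define
\begin{equation}\label{eq:theta}
\Theta(s,\zeta)=\cT(s,s,z),\qquad z=(\Sigma(s)+\kappa I)^{-1/2}\zeta .
\end{equation}
With $\zeta$ standard Gaussian, this is our substitute for $Bs$. The two linear terms in Lemma \ref{lem:wick}(3) will become its Gaussian part and its Onsager part.

\begin{proposition}\label{prop:sf}
For all $K,R,\eta$ there is $\kappa_0>0$ such that the following holds for each fixed $\kappa\in(0,\kappa_0]$. Let $D\subset\mathbb B_R$ be finite, let $h:D\to\R$, and let $\zeta\sim\mathcal N(0,I_n)$. With probability $1-o(1)$, uniformly in $D$ and $h$,
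\[
\max_{s\in D}\{\ip s{Bs}+h(s)\}\le\max_{s\in D}\{\ip s{\Theta(s,\zeta)}+h(s)\}+\eta n .
\]
\end{proposition}

\subsection{Construction of the model}\label{ss:model}

\begin{lemma}\label{lem:model}
Fix $J$ and parameters $(R_j,\kappa_j)_{j\le J}$, and let $\Theta_j$ be the corresponding maps \eqref{eq:theta}. Let $\mathcal G\subset(\R^n)^J$ have standard Gaussian measure $1-o(1)$, and let $s_j:\mathcal G\to\mathbb B_{R_j}$ be Borel. There are a cavity model $(\sU_{jk})_{j\le J,k\le N}$ and a random element $\zeta=(\zeta_1,\dots,\zeta_J)$ of $\mathcal G$ on it such that, with $s_j=s_j(\zeta)$,
\[
\Big\|\Theta_j(s_j,\zeta_j)-\sum_kB_k(\sU_{jk}+\sU_{jk}^*)s_j\Big\|\le\sqrt{\kappa_jn}+o(\sqrt n),\qquad j\le J .
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

By scaling we may take $R=1$. Fix a large integer $J$ and put $c=1/(8KJ)$. In this proof $C$ depends only on $K$.

\medskip\noindent(\textbf{Step 1}). The function $\inf_F|y-Ax|$ is $\sqrt K$-Lipschitz in $(g_k)$ and vanishes with probability at least $e^{-cn}$. By Gaussian concentration its mean is at most $\sqrt{2Kcn}=\frac12\sqrt{n/J}$. Replace $F$ by a finite subset, chosen so that this mean increases by at most $1$. Then $\min_F|y-Ax|^2\le n/J$ with probability $1-o(1)$. By Lemma \ref{lem:norm}, this remains true after we discard the points of $F$ with $|y|>C\sqrt n$.

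Write $A=J^{-1/2}\sum_jA^j$ with independent copies $A^j$. Let $\sigma(x)=\ip x{\E[A^\top A]x}$ and
\[
P(x,y;u_1,\dots,u_J)=\Big|y-\frac1{\sqrt J}\sum_ju_j\Big|^2-\frac1J\sum_j|u_j|^2+\sigma(x).
\]
Lemma \ref{lem:norm} shows that, with probability $1-o(1)$,
\[
m_0:=\min_FP(x,y;A^1x,\dots,A^Jx)\le Cn/\sqrt J .
\]
The function $P$ is affine in each $u_j$:
\begin{equation}\label{eq:affine}
P=-2\ip w{u_j}+(\text{terms without }u_j),\qquad w=\frac y{\sqrt J}-\frac1J\sum_{i\ne j}u_i .
\end{equation}

\medskip\noindent(\textbf{Step 2}). We use the results above in dimension $2n$, with
\[
B=\begin{pmatrix}0&A\\A^\top&0\end{pmatrix},\qquad s=(w,x),\qquad \ip s{Bs}=2\ip w{Ax}.
\]
Let $\zeta_1,\dots,\zeta_J$ be independent standard Gaussian vectors, independent of the $A^j$. Given parameters $(R_j,\kappa_j)$, let $\mathcal N_j$ be a finite $1$-net of $\mathbb B_{R_j}$, and let $u_j(w,x)$ be the first block of $\Theta_j((w,x),\zeta_j)$. Since $\hat B$ has the block structure of $B$, we have $\ip s{\Theta_j(s,\zeta_j)}=2\ip w{u_j(w,x)}$. Define
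\[
m_j=\min P\big(x,y;u_1(w_1,x),\dots,u_j(w_j,x),A^{j+1}x,\dots,A^Jx\big),
\]
where the minimum is over $(x,y)\in F$ and $w_i\in\mathcal N_i$, $i\le j$.

The parameters are chosen in turn. With probability $1-o(1)$, all $\|A^i\|_\op\le C$ and all $|\zeta_i|\le2\sqrt n$. By \eqref{eq:bounds}, the vector $w$ in \eqref{eq:affine} then lies in $\mathbb B_{R_j}$ for every configuration in $m_{j-1}$, where $R_j\ge1$ depends only on $K$, $J$ and the earlier parameters. With this $R_j$, choose $\kappa_j\le J^{-2}$ so that Proposition \ref{prop:sf} holds with error $n/J^2$.

Condition on $(\zeta_i)_{i<j}$ and $(A^i)_{i>j}$. Rounding $w$ to $\mathcal N_j$ in \eqref{eq:affine} changes $P$ by $O(\sqrt n)$. Let $D$ be the set of the resulting pairs $s=(w,x)$. Let $-h(s)$ be the least value of the terms without $u_j$ among the configurations that give $s$. Up to $O(\sqrt n)$, the left maximum in Proposition \ref{prop:sf}, formed with $A^j$, equals $-m_{j-1}$, and the right maximum is at most $-m_j$. So $m_j\le m_{j-1}+2n/J^2$ with probability $1-o(1)$.

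It follows that $\mathcal G=\{m_J\le Cn/\sqrt J\}$ has probability $1-o(1)$. This event depends only on $\zeta_1,\dots,\zeta_J$.

\medskip\noindent(\textbf{Step 3}). Let $(X,Y,w_1,\dots,w_J)$ attain $m_J$, as a function of $\zeta\in\mathcal G$. Apply Lemma \ref{lem:model} with $s_j=(w_j,X)$. Let $\sA^j=\sZ^j+\sO^j$ be the operator built from $A$ and $(\sU_{jk})_k$, and write $u_j=u_j(w_j,X)$. For large $n$,
\begin{equation}\label{eq:final}
(X,Y)\in F,\qquad P(X,Y;u_1,\dots,u_J)\le\frac{Cn}{\sqrt J},\qquad \|u_j-\sA^jX\|\le\frac{2\sqrt n}J .
\end{equation}
We have $\|\sZ^jX\|^2=\E\sigma(X)\le Kn$. The adjoints of the $\sO^j$ have orthogonal ranges and norms at most $\sqrt K$, so $\sum_j\|\sO^jX\|^2\le Kn$. Hence
\[
\frac1J\sum_j\|u_j\|^2\le\E\sigma(X)+\frac{Cn}{\sqrt J}.
\]
Taking the mean of $P$ in \eqref{eq:final} gives $\|Y-J^{-1/2}\sum_ju_j\|^2\le Cn/\sqrt J$.

Finally, the maps $\sU_k=J^{-1/2}\sum_j\sU_{jk}$ form a cavity model with $\sA=J^{-1/2}\sum_j\sA^j$. By \eqref{eq:final}, $\|Y-\sA X\|\le CJ^{-1/4}\sqrt n$. It remains to take $J$ large. \qed

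\section{Proofs of technical results in Section \ref{sec:steps}}\label{sec:tech}

\subsection{Proof of Lemma \ref{lem:wick}}

Let $\rho\in[1/\log n,2/\log n]$ and $t^2=3/\rho$. Let $\omega$ consist of three copies of $v$, each with independent $\mathcal N(0,t^2I)$ noise added. Their average is a sufficient statistic, and is the channel of Lemma \ref{lem:tools}(4). This gives the information bound. Since $\E\tr\cov'(v)\le rR^2n$, integrating the derivative formula in that lemma shows that (1) holds for some $\rho$ in the interval.

Let $a'=a+tg_1$, $b'=b+tg_2$ and $c'=c+tg_3$ be taken from the three different copies. By \eqref{eq:bounds},
\[
\cS[a'b'^\top]-\cS[ab^\top]=t\cS[g_1b^\top]+t\cS[ag_2^\top]+t^2\cS[g_1g_2^\top]
\]
has mean squared Frobenius norm $O(t^4)$. Conditional expectation is the best approximation, so (2) follows. Also, $D_1=\cS[a'b'^\top]-\cS[\E'ab^\top]$ and $D_2=\cS[a'c'^\top]-\cS[\E'ac^\top]$ satisfy $\E\|D_i\|_F^2=O(t^4)$.

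Trilinearity gives the identity
\[
\varrho(a,b,c)=D_1c+D_2b-\cT(a',b',c')-t\cT(g_1,b,c)+t^2\cT(a',g_2,g_3).
\]
By \eqref{eq:bounds}, the last two terms have $L^2$ norm $O(t^3)$. The third term is a function of $\omega$. For the first term,
\[
\E'|D_1(c-\E'c)|^2\le\|D_1\|_F^2\,\|\cov'(v)\|_F=o_{\mathbf P}(n),
\]
and the second is the same. So $\E'|\varrho-\E'\varrho|^2=o_{\mathbf P}(n)$. Since $|\varrho|=O(\sqrt n)$, this proves (3). \qed

\subsection{Proof of Lemma \ref{lem:cells}}

Take a maximal subset of $\mathbb B_R$ on which the matrices $\cS[ss^\top]$ are $n^{1/8}$-separated in Frobenius norm. Let $v$ be uniform on this finite set. By Lemma \ref{lem:wick}(2), $v$ can be recovered from $\omega$ with probability $1-o(1)$. By Lemma \ref{lem:tools}(3), the set has $e^{O(n/\log n)}$ elements. Let $\Sigma(s)$ be the nearest to $\cS[ss^\top]$ of their images. \qed

\subsection{Families of replicas}

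Fix a cell, on which $\Sigma(s)=\Sigma$. Consider the Gaussian processes
\[
\mathcal H(s)=\ip s{Bs},\qquad \mathcal L(s)=\ip s{\Theta(s,\zeta)}=\ip{(\Sigma+\kappa I)^{-1/2}\zeta}{\cT(s,s,s)} .
\]
Both have variance $O(n)$. Put
\[
\Delta(s,s')=\frac1n\Big(\var\big(\mathcal H(s)-\mathcal H(s')\big)-\var\big(\mathcal L(s)-\mathcal L(s')\big)\Big).
\]
The Sudakov--Fernique theorem would require $\Delta\le0$. The next lemma replaces this condition.

\begin{lemma}\label{lem:clique}
Let $\eta',c>0$ and $\kappa\le\eta'/(32R^2)$. There is $k=k(K,R,\eta',c)$ with the following property. Let $s_1,\dots,s_k$ be random points of the cell and $p\in\mathbb B_R$. Suppose that
\begin{equation}\label{eq:pinned}
\Prob\big(\ip e{s_l-p}\ge\delta\sqrt n\big)\le Ce^{-c\delta^4n}\qquad\text{for all }l,\ |e|=1,\ 0<\delta\le1,
\end{equation}
where $C$ may depend on $k$. Then, for large $n$, it cannot hold almost surely that $\Delta(s_l,s_{l'})\ge\eta'$ for all $l\ne l'$.
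\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:wick}, with trivial $\vartheta$, to the $s_l$ and their pairwise sums and differences.

\medskip\noindent(\textbf{Step 1}). Let $\Pi$ be a deterministic orthogonal projection of rank at most $c\delta^4n/4$. By \eqref{eq:pinned} and a $\frac12$-net of the unit sphere of its range,
\[
\Prob\big(|\Pi(s_l-p)|\ge2\delta\sqrt n\big)\le Ce^{-c\delta^4n/2}.
\]
By Lemma \ref{lem:tools}(3), this probability is still $o(1)$ when $\Pi$ depends on $\omega$. The case of rank one shows that $|\E's_l-p|=o_{\mathbf P}(\sqrt n)$.

\medskip\noindent(\textbf{Step 2}). Take a pair $s=s_l$, $s'=s_{l'}$, and put $a=s-s'$ and $b=s+s'$. Write $\approx$ for equality up to $o_{\mathbf P}(n)$. By Step 1, $|\E'a|=o_{\mathbf P}(\sqrt n)$. So Lemma \ref{lem:wick}(3) gives $\E'\ip a\varrho\approx0$ for each of the vectors $\varrho$. Also, Lemma \ref{lem:wick}(1) gives
\begin{equation}\label{eq:rule}
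\E'\ip a{Dv_i}\approx0
\end{equation}
whenever $D$ is a function of $\omega$ with $\|D\|_\op=O(1)$ and $\|D\|_F=O(n^{1/8})$. In such expressions we may therefore replace $\cS[\E'ss^\top]$ and $\cS[\E's's'^\top]$ by $\Sigma$.

Let $d=\cT(s,s,s)-\cT(s',s',s')$. These facts give $\E'\ip ad\approx2\E'\ip a{\Sigma a}$. The increment of $\mathcal L$ has variance
\[
\ip d{(\Sigma+\kappa I)^{-1}d}\ge4\ip ad-4\ip a{(\Sigma+\kappa I)a}.
\]
Its conditional mean is therefore at least $4\E'\ip a{\Sigma a}-\eta'n/2-o_{\mathbf P}(n)$.

The increment of $\mathcal H$ is $\ip a{Bb}$, with variance $\ip a{\cT(b,b,a)}$. We have
\[
\E'\ip a{\cT(b,b,a)}\approx\E'\ip a{\cS[\E'bb^\top]a}+\E'\ip a{\cS[\E'ba^\top]b}.
\]
Since $bb^\top\preceq2ss^\top+2s's'^\top$, the first term is at most $4\E'\ip a{\Sigma a}+o_{\mathbf P}(n)$. In the second, write
\[
\E'ba^\top=\E'(ss^\top-s's'^\top)-N_{ll'},\qquad N_{ll'}=\E'(ss'^\top-s's^\top).
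\]
The symmetric part is negligible by \eqref{eq:rule}. Since $\cS[N_{ll'}]$ is antisymmetric, the rest equals $-\ip{N_{ll'}}{\cS[N_{ll'}]}$. Altogether,
\begin{equation}\label{eq:anti}
n\,\E'\Delta(s_l,s_{l'})\le\eta'n/2+|\ip{N_{ll'}}{\cS[N_{ll'}]}|+o_{\mathbf P}(n).
\end{equation}

\medskip\noindent(\textbf{Step 3}). We show that, with probability $1-o(1)$, the middle term in \eqref{eq:anti} is at most $\eta'n/4$ for some pair depending on $\omega$. This will prove the lemma.

Fix a small $\delta$ and let $L=4R^2/(c\delta^4)$. Let $\Pi_l$ project onto the eigenvectors of $\cov'(s_l)$ with eigenvalue above $L$. Its rank is at most $c\delta^4n/4$. Put $t_l=(I-\Pi_l)(s_l-\E's_l)$. By Step 1, $\E'|s_l-p-t_l|^2\le9\delta^2n$ with probability $1-o(1)$. On this event, $\tilde N_{ll'}=\E'(t_lt_{l'}^\top-t_{l'}t_l^\top)$ satisfies
\[
\|N_{ll'}-\tilde N_{ll'}\|_1\le C_R\delta n,\qquad \|\tilde N_{ll'}\|_F^2\le4L^2n .
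\]
By \eqref{eq:bounds} we can choose $\delta=\delta(K,R,\eta')$ so that replacing $N$ by $\tilde N$ in \eqref{eq:anti} costs at most $\eta'n/12$.

Let $\nu=\eta'/(48L^2)$. Diagonalize $\cS$ on the antisymmetric matrices. Let $E_1,\dots,E_q$ be the orthonormal eigenmatrices whose eigenvalues have modulus at least $\nu$. By \eqref{eq:bounds}, $q\le K^2/\nu^2$ and $\|\sqrt nE_i\|_\op\le K/\nu$. With $[t,t']=n^{-1}\E'\ip t{t'}$,
\begin{equation}\label{eq:rank}
|\ip{\tilde N_{ll'}}{\cS[\tilde N_{ll'}]}|\le\frac{\eta'n}{12}+4Kn\sum_{i\le q}[t_l,\sqrt nE_it_{l'}]^2 .
\end{equation}

Color each pair $l<l'$ by the numbers $[t_l,t_{l'}]$ and $[t_l,\sqrt nE_it_{l'}]$, $i\le q$, rounded to multiples of $1/M$. The number of colors is bounded independently of $n$ and $k$. If $k$ is large, Ramsey's theorem gives $2M$ indices whose pairs all have the same color. Let $u$ and $u'$ be the averages of $t_l$ over the first $M$ and the last $M$ of them. Expanding the square gives $[u-u',u-u']\le C_R/M$. By antisymmetry,
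\[
[u,\sqrt nE_iu']=[u,\sqrt nE_i(u'-u)]=O(M^{-1/2}).
\]
The left side is within $2/M$ of $[t_l,\sqrt nE_it_{l'}]$ for every pair $l<l'$ of the chosen indices. For $M$ large, the last term of \eqref{eq:rank} is thus at most $\eta'n/12$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sf}}

\noindent(\textbf{Step 1}). Restricted to one cell, each of the two maxima is an $O(\sqrt n)$-Lipschitz function of standard Gaussians. There are $e^{o(n)}$ cells. By concentration it suffices to prove, for $D$ inside one cell, that
\begin{equation}\label{eq:goal}
\E\max_D(\mathcal H+h)\le\E\max_D(\mathcal L+h)+\eta n/2 .
\end{equation}
Cover $\mathbb B_R$ by sets of diameter $\delta\sqrt n$, and keep in each set one point of $D$ that maximizes $h$. For $\delta=\delta(K,R,\eta)$ small, this lowers the left side by at most $2R\delta n\,\E\|B\|_\op\le\eta n/8$. It does not raise the right side. So we may assume $|D|\le e^{C_0n}$, with $C_0=C_0(K,R,\eta)$, and prove \eqref{eq:goal} with error $\eta n/4$. Set
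\[
\beta=8(C_0+R^2+1)/\eta,\qquad \eta'=\eta/(8\beta),\qquad \kappa_0=\eta'/(32R^2).
\]

\medskip\noindent(\textbf{Step 2}). The kernel $\Delta$ is a difference $C_+-C_-$ of positive semidefinite kernels with $|C_+|+|C_-|\le L$, for a constant $L$. To see this, expand the variances and use $2(v+v')=(v+1)(v'+1)-(v-1)(v'-1)$ for the diagonal terms. By the binomial and Schur product theorems,
\[
(4L)^{-j}\Delta^j=C_{j,+}-C_{j,-},
\]
where $C_{j,\pm}$ are positive semidefinite and bounded by $4^{-j}$. For $i=(j,\pm)$ with $1\le j\le n$, let $G_i$ be independent centered Gaussian processes on $D$ with covariance $C_i$. We take these, $\mathcal H$ and $\mathcal L$ to be independent.

Put $\phi(s)=(s,(G_i(s))_i)$ and $\pi^0=(0,(\sqrt n)_i)$. For $q\in[0,1]$ and $\pi=(p,(\pi_i)_i)$, define
\begin{align*}
\Phi(q,\pi)&=\log\sum_{s\in D}\exp\Big(\beta\big(\sqrt q\,\mathcal H(s)+\sqrt{1-q}\,\mathcal L(s)+h(s)\big)+\ip\pi{\phi(s)}\Big),\\
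V(q)&=\max_\pi\big\{\E\Phi(q,\pi)-\tfrac12|\pi-\pi^0|^2\big\}.
\end{align*}
The maximum is attained, because the variances of the $G_i$ are at most $1/4$. Fix a maximizer $\pi$. Let $s_1,s_2,\dots$ be conditionally independent samples from the Gibbs measure of $\Phi(q,\pi)$. From now on $\E$ and $\Prob$ include these samples, and $\Delta_{ll'}=\Delta(s_l,s_{l'})$.

The first-order condition is $\pi-\pi^0=\E\phi(s_1)$. It gives $p=\E s_1$ and, by Gaussian integration by parts,
\[
\pi_i-\sqrt n=\pi_i\,\E[C_i(s_1,s_1)-C_i(s_1,s_2)].
\]
The last expectation lies in $[0,1/4]$, so $\sqrt n\le\pi_i\le\frac43\sqrt n$. Jensen's inequality now gives
\[
0\le V(q)-\E\Phi(q,0)\le(R^2+1)n .
\]
The function $V$ is Lipschitz. Where it is differentiable, the envelope theorem and integration by parts give $V'(q)=\frac14\beta^2n\,\E\Delta_{12}$. We will show that
\begin{equation}\label{eq:claim}
\sup_q\Prob(\Delta_{12}\ge2\eta')=o(1).
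\end{equation}
Then $V(1)\le V(0)+\beta^2\eta'n$ for large $n$, and so
\[
\E\max_D(\mathcal H+h)\le\E\max_D(\mathcal L+h)+(C_0+R^2+1)n/\beta+\beta\eta'n .
\]
The error is $\eta n/4$, as required.

\medskip\noindent(\textbf{Step 3}). For $|u|=\delta\sqrt n$ with $\delta\le1$, let
\[
\Xi=\Phi(q,\pi+u)-\Phi(q,\pi)-\ip u{\pi-\pi^0}.
\]
Then $e^\Xi$ is the Gibbs average of $\exp\ip u{\phi(s_1)-\E\phi(s_1)}$. Maximality of $\pi$ gives $\E\Xi\le|u|^2/2$, and $\Xi$ is an $O(\sqrt n)$-Lipschitz function of standard Gaussians. For $\theta\in[0,1]$, Jensen's inequality and concentration give
\[
\E\exp\big(\theta\ip u{\phi(s_1)-\E\phi(s_1)}\big)\le\E e^{\theta\Xi}\le\exp(\theta\delta^2n/2+C\theta^2n).
\]
Take $\theta$ to be a small multiple of $\delta^2$. For some $c>0$ and every unit vector $e$,
\begin{equation}\label{eq:tail}
\Prob\big(\ip e{\phi(s_1)-\E\phi(s_1)}\ge\delta\sqrt n\big)\le e^{-c\delta^4n}.
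\end{equation}

In particular $G_i(s_1)-\E G_i(s_1)=o_{\mathbf P}(\sqrt n)$. The same holds in $L^1$, since $\E\max_DG_i^2=O(n)$. So for fixed $k$ and any $f=f(s_1,\dots,s_k)$ with $|f|\le1$, we have $\E[fG_i(s_1)]=\E f\,\E G_i(s_1)+o(\sqrt n)$. Integration by parts gives
\[
\E[fG_i(s_1)]=\pi_i\,\E\Big[f\Big(\sum_{l\le k}C_i(s_1,s_l)-kC_i(s_1,s_{k+1})\Big)\Big].
\]
Divide by $\pi_i$, subtract the cases $i=(j,+)$ and $i=(j,-)$, and use $\Delta_{11}=0$. For $\varphi(x)=x^j$ this gives the Ghirlanda--Guerra identity
\begin{equation}\label{eq:gg}
k\,\E[f\varphi(\Delta_{1,k+1})]=\E f\,\E\varphi(\Delta_{12})+\sum_{l=2}^k\E[f\varphi(\Delta_{1l})]+o(1).
\end{equation}
It holds trivially for constants, and hence for every continuous $\varphi$ on $[-L,L]$.

\medskip\noindent(\textbf{Step 4}). Suppose \eqref{eq:claim} fails. Then $\Prob(\Delta_{12}\ge2\eta')\ge\alpha>0$ along some sequence of $n$ and $q$. Let $\eta_k=(1+1/k)\eta'$. Let $f_k$ be the indicator that $\Delta_{ll'}\ge\eta_k$ for all $l<l'\le k$, with $f_1=1$. Choose a continuous $\varphi$ with values in $[0,1]$ that equals $1$ on $(-\infty,\eta_{k+1}]$ and $0$ on $[\eta_k,\infty)$. With $f=f_k$ the sum in \eqref{eq:gg} vanishes. By a union bound and symmetry,
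\[
\E f_{k+1}\ge\E f_k-k\,\E[f_k\varphi(\Delta_{1,k+1})]\ge\alpha\,\E f_k-o(1).
\]
Thus $\E f_k\ge\alpha^{k-1}-o(1)$ for every fixed $k$.

Take $k$ from Lemma \ref{lem:clique}, with $c$ as in \eqref{eq:tail}, and condition on $f_k=1$. By \eqref{eq:tail}, the conditional law of $(s_1,\dots,s_k)$ satisfies \eqref{eq:pinned}. Under it, $\Delta_{ll'}\ge\eta'$ for all pairs. This contradicts the lemma. \qed

\subsection{Proof of Lemma \ref{lem:model}}

\noindent(\textbf{Step 1}). We may assume that $|\zeta_j|\le2\sqrt n$ on $\mathcal G$. Let $\zeta$ be standard Gaussian conditioned on $\mathcal G$. Let $\vartheta$ record the cells of $s_1,\dots,s_J$, and let $z_j$ be as in \eqref{eq:theta}. Apply Lemma \ref{lem:wick} to $(s_j,z_j)_{j\le J}$. The relative entropy of the law of $\zeta$ given $(\vartheta,\omega)$, with respect to the standard Gaussian law, has mean
\[
-\log\Prob(\mathcal G)+I(\zeta;\vartheta,\omega)=o(n),
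\]
by Lemmas \ref{lem:wick} and \ref{lem:cells}. By Markov's inequality we can fix a value of $(\vartheta,\omega)$ for which this relative entropy is $o(n)$ and, for every $j$,
\[
\|\cov'(s_j)\|_\op=o(n),\qquad \E'|\varrho(s_j,s_j,z_j)-\E'\varrho(s_j,s_j,z_j)|^2=o(n).
\]
We work under this conditional law and drop the prime from $\E'$.

By Lemma \ref{lem:tools}(2), we can couple $\zeta$ with a standard Gaussian $\tilde\zeta$ so that $\|\zeta-\tilde\zeta\|=o(\sqrt n)$. Put
\[
\Sigma_j=\cS[\E s_js_j^\top],\qquad \tilde z_j=(\Sigma_j+\kappa_jI)^{-1/2}\tilde\zeta_j .
\]
We have $\|\Sigma_j-\Sigma(s_j)\|_F\le n^{1/8}$. A Lipschitz function on the real line is also Lipschitz on symmetric matrices in Frobenius norm. Hence $\|z_j-\tilde z_j\|=o(\sqrt n)$. By \eqref{eq:bounds}, each term of $\varrho(s_j,s_j,z)$ is a bounded linear function of $z\in L^2$. Dropping the index $j$ and writing $\bar s=s-\E s$, we obtain
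\begin{equation}\label{eq:planted}
\big\|\Theta(s,\zeta)-\Sigma\tilde z-\cS[\E s\tilde z^\top]s-\E\cT(s,\bar s,\tilde z)\big\|=o(\sqrt n).
\end{equation}

\medskip\noindent(\textbf{Step 2}). We show that $|\E\cT(s,\bar s,\tilde z)|=o(\sqrt n)$. Fix $p$ with $|p|=\sqrt n$. By \eqref{eq:sym}, $\ip p{\cT(s,\bar s,\tilde z)}=\ip s{M\bar s}$, where $M=\cS[p\tilde z^\top]$. This is a centered Gaussian matrix, say $M=\sum_i\tilde g_iM_i$. Since $M^\top e=\hat B(p,e)\tilde z$, the bounds \eqref{eq:bounds} give $\|\E MM^\top\|_\op=O(1/n)$. Therefore $\tr\E M^\top M=O(1)$, and
\[
\E\|M^\top M-\E M^\top M\|_F^2\le2\sum_{i,l}\|M_i^\top M_l\|_F^2=2\|\E MM^\top\|_F^2=O(1/n).
\]
It follows that
\[
\E|M\bar s|^2\le\|\cov(s)\|_\op\tr\E M^\top M+O(\sqrt n)=o(n),
\]
uniformly in $p$. This proves the claim.

\medskip\noindent(\textbf{Step 3}). Let $\Omega$ carry $(\zeta,\tilde\zeta)$ and an independent infinite sequence of standard Gaussians. The space $\mathcal E=L^2(\Omega;\R^N)$ is separable. From the extra Gaussians, build independent isonormal processes $\gamma_1,\dots,\gamma_J$ on $\mathcal E$. Define $T_j:\mathcal E\to\R^n$ by $T_j\phi=\sum_k\E[\phi_kB_ks_j]$. Then $T_jT_j^*=\Sigma_j$, so
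\[
Q_j=I-T_j^*(\Sigma_j+\kappa_jI)^{-1}T_j\succeq0 .
\]
The maps $\Gamma_j(\phi)=\ip{\tilde z_j}{T_j\phi}+\gamma_j(Q_j^{1/2}\phi)$ are independent isonormal processes on $\mathcal E$. So $\sU_{jk}\phi=\Gamma_j(\phi e_k)$, for $\phi\in L^2(\Omega)$, defines a cavity model.

The $i$th coordinate of $\sum_kB_k\sU_{jk}s_j$ is $\Gamma_j(T_j^*e_i)$. This vector therefore equals $\Sigma_j\tilde z_j$ plus a centered Gaussian vector with covariance $T_jQ_jT_j^*\preceq\kappa_jI$. Next, $s_j$ is independent of $\gamma_j$, so $\E[s_j\,\sU_{jk}\phi]=\E[s_j\tilde z_j^\top]\,\E[\phi B_ks_j]$. This means that
\[
\sum_kB_k\sU_{jk}^*s_j=\cS[\E s_j\tilde z_j^\top]s_j .
\]
Comparison with \eqref{eq:planted} completes the proof. \qed

\section{Proofs of remaining results in Section \ref{sec:main}}\label{sec:rest}

\subsection{Proof of Corollary \ref{cor:gordon}}

If (1) fails, apply Theorem \ref{thm:main} with accuracy $\epsilon/2$ to $F=\{(x,y):x\in D,\ \Psi(x,y)\le\Psi_*-\epsilon\sqrt n\}$. It gives $\E\Psi(X,\sA X)\le\Psi_*-\epsilon\sqrt n/2$, which is impossible.

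For (2), let $\mu$ be the law of $(x,Ax)$. Let $\mathcal C$ be the convex hull of the laws of pairs $(X,\sA X)$ with $X\in\mathbb B_R$. If $\Psi$ is $1$-Lipschitz on $\R^{2n}$, part (1) and Gaussian concentration give
\[
\int\Psi\,d\mu\ge\E\min_{\mathbb B_R}\Psi(x,Ax)\ge\inf_{\nu\in\mathcal C}\int\Psi\,d\nu-\epsilon\sqrt n/2 .
\]
The $1$-Lipschitz functions that vanish at $0$ form a convex set that is compact for locally uniform convergence, and the integrals are continuous on it. The minimax theorem and Kantorovich duality give $\inf_{\nu\in\mathcal C}W_1(\mu,\nu)\le\epsilon\sqrt n/2$. \qed

\subsection{Proof of Corollary \ref{cor:pp}}

Let $A$ have rows $G_i^\top/\sqrt n$, and put $x=\sqrt nQ$. For $y\in\R^{m\times r}$, let $\Psi(y)$ be $-\sqrt m$ times the $W_2$-distance from the empirical law of its rows to $\mathcal N(0,I_r)$. This function is $1$-Lipschitz. Apply Corollary \ref{cor:gordon}(1) to the block diagonal matrix with $r$ copies of $A$.

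In a cavity model, let $X^\top X=nI_r$ almost surely. By Lemma \ref{lem:rules}(1), $\sZ_AX$ has independent standard Gaussian entries and $\|\sO_AX\|^2\le rn$. Hence $\E\Psi(\sA X)\ge-\sqrt{rn}-o(\sqrt m)$, which gives the upper bound.

For the lower bound, let $Q$ consist of the top $r$ right singular vectors, as in \cite{MZ}. The second moment of the empirical law tends to $r(1+\alpha^{-1/2})^2$. Its distance to $\mathcal N(0,I_r)$ is therefore at least $\sqrt{r/\alpha}-o_{\mathbf P}(1)$. \qed

\subsection{Proof of Theorem \ref{thm:amp}}

By symmetry we consider only upper deviations. Given $x=(x_0,\dots,x_{T-1})$ and $y=(y_0,\dots,y_{T-1})$, put $z^{t+1}=y_t-\sum_{s\le t}\cS[R_{t,s}]x_{s-1}$. Let $F$ be the set of pairs with
\[
|x|\le C\sqrt n,\qquad x_t=f_t(z^1,\dots,z^t)\ \text{ for all }t,\qquad \psi(z)\ge\E\psi(Z)+\epsilon\sqrt n .
\]
We have $\|\cS[R_{t,s}]\|_\op\le K^2$, so the norm bound holds along \eqref{eq:amp} on the event of Lemma \ref{lem:norm}. If the theorem fails, the deviation has probability $e^{-o(n)}$ along some sequence. Theorem \ref{thm:main}, applied to $T$ diagonal copies of $A$, then gives a model and $(X,Y)\in F$ with $\|Y_t-\sA X_t\|=o(\sqrt n)$.

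In this model define $Z^{t+1}=\sZ_Af_t(Z^1,\dots,Z^t)$. By Lemma \ref{lem:rules}, this sequence has the law of the state evolution and solves \eqref{eq:amp} exactly, with $\sA$ in place of $A$. The sequence $z$ built from $(X,Y)$ solves the same recursion up to $o(\sqrt n)$. The recursion is Lipschitz in $L^2$, so $\|z-Z\|=o(\sqrt n)$. This contradicts $\psi(z)\ge\E\psi(Z)+\epsilon\sqrt n$. \qed

\section{Proofs for Section \ref{sec:ls}}\label{sec:lsproof}

\subsection{The solution in a cavity model}\label{ss:solution}

Let $(\gamma,b)$ solve \eqref{eq:fpe}. We rescale as in \cite{BHX}. Replace $A$ by $\diag(1-b)^{1/2}A\diag(\tau)^{1/2}$, whose variances are $S_{ij}=(1-b_i)\mathscr V_{ij}\tau_j$. Put
\[
x_j=\frac{\mu_j-\mu_{0j}}{\sqrt{\tau_j}},\qquad \tilde\xi_i=\sqrt{1-b_i}\,\xi_i,\qquad h_j=\frac{\gamma_j^2}{\tau_j},\qquad \varphi_j(x)=\mathsf f(\mu_{0j}+\sqrt{\tau_j}\,x).
\]
With $\varphi(x)=\sum_j\varphi_j(x_j)$, the objective \eqref{eq:obj} becomes
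\begin{equation}\label{eq:obj2}
\frac12\sum_i\frac{(\tilde\xi-Ax)_i^2}{1-b_i}+\varphi(x).
\end{equation}
Let $\mathsf p_j=\prox_{\varphi_j}(\cdot\,;1)$. Then $0\le\mathsf p_j'\le1$ and $d_j=\E\mathsf p_j'(\sqrt{h_j}Z_j)$. The definition of $\tau$ and \eqref{eq:fpe} read
\begin{equation}\label{eq:fpe2}
\sum_iS_{ij}=1,\quad \sum_jS_{ij}d_j=b_i,\quad h_j=\sum_iS_{ij}\Big(\tilde\xi_i^2+\sum_lS_{il}\E\mathsf p_l(\sqrt{h_l}Z_l)^2\Big).
\end{equation}

\begin{lemma}\label{lem:sol}
Every cavity model contains vectors $X,W,H$ with $H\sim\mathcal N(0,\diag(h))$ and
\begin{gather}
X=\mathsf p(H),\qquad W=\tilde\xi-\sZ_AX,\qquad H=\sZ_{A^\top}W,\label{eq:sol}\\
(1-b)\circ W=\tilde\xi-\sA X,\qquad \sA^*W=H-X\in\partial\varphi(X).\label{eq:kkt}
\end{gather}
\end{lemma}

\begin{proof}
The entries of $A$ are independent. So $\sZ_AX$ has independent coordinates, and $\E[(\sZ_AX)_i(\sZ_AX')_i]=\sum_jS_{ij}\E[X_jX_j']$. The same holds for $A^\top$.

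Let $H^0=\sZ_{A^\top}w$, where $w$ is deterministic and $w_i^2$ is the last bracket in \eqref{eq:fpe2}. Let $H^{t+1}=\sZ_{A^\top}(\tilde\xi-\sZ_A\mathsf p(H^t))$. These vectors are jointly Gaussian, and each has law $\mathcal N(0,\diag(h))$. Expand $\mathsf p_j$ in Hermite polynomials and use $1-r^k\le k(1-r)$ for $|r|\le1$, together with $\E(\mathsf p_j')^2\le d_j$. This gives
\[
\E\big(\mathsf p_j(H^t_j)-\mathsf p_j(H^{t-1}_j)\big)^2\le d_j\,\E(H^t_j-H^{t-1}_j)^2 .
\]
By \eqref{eq:fpe2}, $\max_j\E(H_j^{t+1}-H_j^t)^2$ contracts at each step by the factor $\max_ib_i<1$. This is the contraction mechanism of \cite{Bol}. The $L^2$ limit satisfies \eqref{eq:sol}. Lemma \ref{lem:rules}(2) gives $\sO_AX=b\circ W$ and $\sO_{A^\top}W=-X$, and \eqref{eq:kkt} follows.
\end{proof}

The vector $X$ has the law of the rescaled $\mu^\seq$, and \eqref{eq:kkt} is the optimality condition for the mean of \eqref{eq:obj2} with $\sA$ in place of $A$.

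\subsection{Proof of Theorem \ref{thm:ls}}

Under (R1) and (R2), $\tau_j$ and $h_j$ are bounded above and below, $S_{ij}\le C/n$, and $\|X\|\le(R-2)\sqrt n$ for a constant $R$. It suffices to show the following for each $1$-Lipschitz $\psi$. With probability $1-e^{-cn}$, every minimizer of \eqref{eq:obj2} \emph{over $\mathbb B_R$} satisfies $\psi(\hat x)<\E\psi(X)+\epsilon\sqrt n$. Indeed, the case $\psi=|\cdot|$ puts all these minimizers in the interior of the ball. By convexity they are then exactly the global minimizers, and we apply the statement to $\pm\psi$.

\medskip\noindent(\textbf{Step 1}). Suppose that the statement fails with probability $e^{-o(n)}$ along some sequence. A minimizer $\hat x$ over $\mathbb B_R$ is characterized by the existence of $\hat w$ with
\[
(1-b)\circ\hat w=\tilde\xi-A\hat x,\qquad \varphi(x')\ge\varphi(\hat x)+\ip{A^\top\hat w}{x'-\hat x}\quad\text{for all }x'\in\mathbb B_R .
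\]
These are constraints on $(\hat w,\hat x)$ and $(A\hat x,A^\top\hat w)$, and $|\hat w|\le C\sqrt n$ on the event of Lemma \ref{lem:norm}. Theorem \ref{thm:main} gives a model with vectors $\hat W,\hat X,Y_1,Y_2$ that satisfy the same constraints, together with
\[
\psi(\hat X)\ge\E\psi(X)+\epsilon\sqrt n,\qquad \|Y_1-\sA\hat X\|+\|Y_2-\sA^*\hat W\|=o(\sqrt n).
\]
Take $X,W,H$ from Lemma \ref{lem:sol} in this model, and put $\delta=\hat X-X$. We will reach a contradiction by showing that $\|\delta\|=o(\sqrt n)$.

Let $D_j=\varphi_j(\hat X_j)-\varphi_j(X_j)-(H_j-X_j)\delta_j\ge0$ and $\mathcal G=\{X\in\mathbb B_R\}$. Gaussian concentration gives $\|\delta\mathbf 1_{\mathcal G^c}\|=o(\sqrt n)$. On $\mathcal G$, the choice $x'=X$ gives $\sum_jD_j\le\ip{Y_2-\sA^*W}\delta$. Also, $(1-b)\circ(\hat W-W)=-\sA\delta$ up to $o(\sqrt n)$ in $L^2$. Taking expectations, we get
\begin{equation}\label{eq:small}
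\|\sA\delta\|^2+\E\Big[\mathbf 1_{\mathcal G}\sum_jD_j\Big]=o(n).
\end{equation}

\medskip\noindent(\textbf{Step 2}). We show that $\delta$ is essentially supported where the penalty is nearly affine. Let $\mathsf q_j(t)=t-\mathsf p_j(t)\in\partial\varphi_j(\mathsf p_j(t))$. For $a\in(0,1)$, let $\mathcal F_j$ be the event that
\[
\mathsf q_j(H_j+a)-\mathsf q_j(H_j)\le a^2\quad\text{or}\quad \mathsf q_j(H_j)-\mathsf q_j(H_j-a)\le a^2 .
\]
Outside $\mathcal F_j$, the subgradient inequality at $\mathsf p_j(H_j\pm a)$ gives $|\delta_j|\le a+D_j/a^2$. So by \eqref{eq:small},
\begin{equation}\label{eq:off}
\sum_j\E\big[|\delta_j|\mathbf 1_{\mathcal F_j^c}\big]\le an+o(n).
\end{equation}
Within any interval of length $a$, the integral of $\mathsf q_j'\ge0$ over the set that defines $\mathcal F_j$ is at most $2a^2$. To see this, use the leftmost point that satisfies the first condition and the rightmost point that satisfies the second. Since $h_j$ is bounded below, summing over intervals gives $\E[\mathsf q_j'(H_j)\mathbf 1_{\mathcal F_j}]\le Ca$. As $\mathsf p_j'+\mathsf q_j'=1$,
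\begin{equation}\label{eq:flat}
\Prob(\mathcal F_j)\le d_j+Ca .
\end{equation}

\medskip\noindent(\textbf{Step 3}). Write $\delta=\delta^0+\delta^\perp$ with $\delta_j^0=\E[\delta_j\mid H_j]$. Take any $W'$ with $\|W'\|^2=n$. Let $H_j'$ be the component of the Gaussian variable $(\sZ_{A^\top}W')_j$ that is independent of $H_j$. Its variance is at most $v_j=\sum_iS_{ij}\E W_i'^2\le C$. By \eqref{eq:fpe2}, $\sum_jv_jd_j\le(1-1/K)n$. Since $\mathcal F_j$ is determined by $H_j$,
\[
(W',\sO_A\delta^\perp)=\sum_j\E[H_j'\delta_j^\perp]=\sum_j\E[H_j'\mathbf 1_{\mathcal F_j}\delta_j^\perp]+\sum_j\E[H_j'\mathbf 1_{\mathcal F_j^c}\delta_j].
\]
By \eqref{eq:flat}, the first sum is at most $\sqrt{(1-1/K+Ca)n}\,\|\delta^\perp\|$. For the second, apply H\"older's inequality to $|H_j'|\cdot|\delta_j|^{1/2}\mathbf 1_{\mathcal F_j^c}\cdot|\delta_j|^{1/2}$ with exponents $4,2,4$. By \eqref{eq:off} it is at most $Cn\sqrt{a+o(1)}$. Since $a$ is arbitrary,
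\begin{equation}\label{eq:contract}
\|\sO_A\delta^\perp\|\le\sqrt{1-1/K}\,\|\delta^\perp\|+o(\sqrt n).
\end{equation}

Let $r_j=\E[\delta_jH_j]/h_j$ and $\alpha_i=\sum_jS_{ij}r_j$. Lemma \ref{lem:rules}(2) gives $\sO_A\delta^0=\alpha\circ W$, so
\begin{equation}\label{eq:adelta}
\sA\delta^0=\sZ_A\delta^0+\alpha\circ(\tilde\xi-\sZ_AX).
\end{equation}
This is orthogonal to $\sZ_A\delta^\perp$, because $\delta_j^\perp$ is orthogonal to $\delta_j^0$ and $X_j$. By \eqref{eq:fpe2}, $\sZ_A$ is an isometry. Therefore
\[
o(n)=(\sA\delta,\sZ_A\delta^\perp)\ge\|\delta^\perp\|^2-\|\delta^\perp\|\,\|\sO_A\delta^\perp\| .
\]
Together with \eqref{eq:contract}, this gives $\|\delta^\perp\|=o(\sqrt n)$.

\medskip\noindent(\textbf{Step 4}). Now $\|\sA\delta^0\|=o(\sqrt n)$, so \eqref{eq:adelta} gives
\begin{equation}\label{eq:last}
\sum_{i,j}S_{ij}\E(\delta_j^0-\alpha_iX_j)^2=o(n).
\end{equation}
Projecting onto $H_j$ shows that $\sum_{i,j}S_{ij}h_j(r_j-\alpha_id_j)^2=o(n)$. By \eqref{eq:fpe2},
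\[
(1-b_i)\alpha_i=\sum_jS_{ij}(r_j-\alpha_id_j),
\]
and the Cauchy--Schwarz inequality gives $|\alpha|^2=o(n)$. Since $\sum_jS_{ij}\E X_j^2\le C$ and $\sum_iS_{ij}=1$, \eqref{eq:last} yields $\|\delta^0\|=o(\sqrt n)$. So $\|\delta\|=o(\sqrt n)$, which is the desired contradiction. \qed

\subsection{Proof of Proposition \ref{prop:lasso}}

We first bound an arbitrary solution, with constants that depend only on $K$. By \eqref{eq:kkt}, $X$ minimizes the mean of \eqref{eq:obj2} with $\sA$ in place of $A$. Compare it with the deterministic point $\mu=0$. With $e_j=\E|\mu_j^\seq|$,
\[
\frac12\sum_i(1-b_i)\E W_i^2+\lambda\sum_je_j\le\frac12|\xi|^2+\frac12\sum_{i,j}\mathscr V_{ij}\mu_{0j}^2\le Cn .
\]
In particular $\gamma_j^2/\tau_j^2=\sum_i\mathscr V_{ij}(1-b_i)\E W_i^2\le C$.

Let $\theta_j=\lambda\tau_j$ be the soft threshold. We claim that
\[
\theta_jd_j\le2|\mu_{0j}|+C\sqrt{\theta_je_j}.
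\]
This is clear if $|\mu_{0j}|\ge\theta_j/2$. Otherwise put $t_\pm=(\theta_j\pm\mu_{0j})/\gamma_j\ge\theta_j/(2\gamma_j)$. Then $d_j=\sum_\pm\Prob(Z_j>t_\pm)$ and $e_j=\gamma_j\sum_\pm\E(Z_j-t_\pm)_+$. The claim follows from the bound $\Prob(Z_j>t)^2\le C\,\E(Z_j-t)_+/t$ for $t>0$, which holds by Gaussian tail asymptotics.

Let $T=\max_j\tau_j$. Summing the claim gives $\sum_j\tau_jd_j\le Cn(1+\sqrt T)$. By \eqref{eq:fpe} and (R1),
\[
T\le K\max_i(1-b_i)^{-1}\le C(1+\sqrt T).
\]
So $T$, $(1-b_i)^{-1}$ and $\gamma_j$ are bounded. Also $\E|\mu^\seq|^2\le|\mu_0|^2+|\gamma|^2\le Cn$, and $\gamma_j^2\ge C^{-1}\sum_i\mathscr V_{ij}\xi_i^2$. This proves (R2).

For existence, regard \eqref{eq:fpe} as a fixed point equation for $(\tau_jd_j,\rho_j)_j\in[0,\infty)^{2n}$. Such a vector determines $b$, $\tau$ and $\gamma>0$ in turn, and these determine a new vector. Extend this map to $\R^{2n}$ by first taking positive parts. It is jointly continuous in the vector and in $1/\lambda\in[0,K]$, and it is constant at $1/\lambda=0$. Its fixed points are uniformly bounded by the argument above. Homotopy invariance of the Brouwer degree gives a fixed point for every $\lambda\ge1/K$. \qed

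\appendix

\section{Auxiliary results}

The following facts are standard. See \cite{BLMbook} for (1) and (3), \cite{Tal} for (2), and \cite{Eld,EM} for (4).

\begin{lemma}\label{lem:tools}
Let $g$ be a standard Gaussian vector.
\begin{enumerate}
\item If $\phi$ is $L$-Lipschitz, then $\log\E e^{t(\phi(g)-\E\phi(g))}\le t^2L^2/2$ for all $t\in\R$.
\item If a law has relative entropy $H$ with respect to the law of $g$, then the two laws are within $W_2$-distance $\sqrt{2H}$.
\item Let $\mathbb Q$ be the product of the marginal laws of $(v,\omega)$. For every event $E$ determined by $(v,\omega)$, we have $\Prob(E)\log(1/\mathbb Q(E))\le I(v;\omega)+\log2$.
\item Let $v$ be bounded and independent of $g$, and let $\omega=v+\rho^{-1/2}g$. Then $I(v;\omega)\le\rho\,\E|v|^2/2$ and $\frac{d}{d\rho}\E\tr\cov(v\mid\omega)=-\E\|\cov(v\mid\omega)\|_F^2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:norm}
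Let $A^1,\dots,A^J$ be independent copies of a $K$-mean-field matrix $A$. For a universal $C$, with probability at least $1-e^{-n}$,
\[
\Big\|\frac1J\sum_j(A^j)^\top A^j-\E A^\top A\Big\|_\op\le\frac{CK}{\sqrt J}.
\]
Also $\Prob(\|A\|_\op>C\sqrt K)\le e^{-n}$ and $\E\|A\|_\op\le C\sqrt K$.
\end{lemma}

\begin{proof}
For a unit vector $e$, the sum $J^{-1}\sum_j|A^je|^2$ is a Gaussian quadratic form with at most $nJ$ nonzero eigenvalues, each at most $K/(nJ)$. Bernstein's inequality and a $\frac14$-net of the sphere give the first claim. The others follow from the case $J=1$ and Gaussian concentration.
\end{proof}

\end{document}
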